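\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[authoryear,round]{natbib}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{problem}{Problem}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\T}{\mathsf{T}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\tr}{\operatorname{Tr}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\KL}{\mathsf{KL}}
\newcommand{\SOS}{\mathsf{SOS}}
\newcommand{\cost}{\mathsf{cost}}
\newcommand{\val}{\mathsf{val}}
\newcommand{\NEXP}{\mathsf{NEXP}}

\title{Volume without Randomness:\\ Deterministic Approximation Schemes for Polytopes and Spectrahedra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
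\maketitle

\begin{abstract}
Sampling estimates the volume of a convex body in $\R^d$ to any accuracy in polynomial time. A deterministic algorithm with a membership oracle, in contrast, needs exponentially many queries to come within a factor of $(1+\eps)^d$. We show that this obstacle disappears when the body is described by linear and semidefinite constraints.

For every fixed $\eps>0$, we give a deterministic algorithm that approximates the volume of a polytope with $m$ inequalities within $(1+\eps)^m$ in polynomial time. It approximates the volume of any polytope, spectrahedron, or projection of one within $(1+\eps)^d$ in quasi-polynomial time. The algorithm solves one semidefinite program, which searches the low-degree polynomials of Gaussian noise for a sampler of large entropy. The analysis rests on a dimension-free fact: after a little noise, every nonnegative function is close to a low-degree sum of squares. For spectrahedra, much better accuracy would require new circuit lower bounds: a factor of $\exp(d^{1-a})$ in quasi-polynomial time, for any $a>0$, implies $\NEXP\not\subset\mathsf{NC}^1$.
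\end{abstract}

\tableofcontents

\section{Introduction}

We start with a concrete question. How large is the following set of symmetric matrices?
\[
\{X:\ X\succeq0,\ \tr X\le1,\ \langle D_i,X\rangle\ge c_i\ \ \forall i\}\,.
\]
Such truncated PSD cones are the main application of the interior-point method (IPM) for sampling of \citet{KV24}. With random bits, one can sample from this set and estimate its volume to any relative accuracy in polynomial time \citep{DFK91}. Without them, a general-purpose algorithm gets almost nowhere. If the body has dimension $d$ and is seen only through membership queries, then polynomial time forces an error factor of $d^{\Omega(d)}$, and a factor of $(1+\eps)^d$ takes exponential time \citep{Ele86,BF87,BF88}.

Kook and Vempala asked whether the structure of the constraints allows better algorithms than the general-purpose ones, and showed that it saves polynomial factors. The IPM for optimization, which was their model, has one more virtue that its sampling analogue lacks: it is deterministic. So we ask whether structure can take the place of randomness. Even for polytopes, the existence of a deterministic approximation algorithm for the volume is a long-standing question. We study it in the following generality.

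\begin{problem}
Let $S_1,\dots,S_m$ be affine maps from $\R^{d+d'}$ to symmetric matrices of order at most $n$, with rational coefficients. The goal is:
\begin{align}
\text{estimate }&\log\vol K\text{ deterministically}\,,\tag{$\mathsf{detVol}$}\label{eq:problem}\\
\text{where }&K:=\{x\in\R^d:\ \exists y,\ (x,y)\in Q\}\,,\qquad Q:=\{v:\ S_i(v)\succeq0\ \ \forall i\in[m]\}\,.\nonumber
\end{align}
We assume that some $v$ has $S_i(v)\succ0$ for all $i$, that $Q$ lies in the ball of radius $2^b$ about the origin and contains a ball of radius $2^{-b}$, and that the coefficients have bit length at most $b$. We write $N:=d+d'+mn$.
\end{problem}

The body $K$ is a \emph{spectrahedron} if $d'=0$, and a \emph{polytope} if also $n=1$. In general we call it a \emph{shadow}. For a bounded full-dimensional polytope without trivial inequalities, the assumptions hold automatically with $b$ polynomial in the input length.

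In this paper, we solve \eqref{eq:problem} up to an additive error of $\eps d$. The main tool is an approximation theorem for sums of squares (\S\ref{sec:sos}). In \S\ref{sec:program} we use it to turn the search for a good sampler into a small semidefinite program. In \S\ref{sec:barrier} we show that an error of $d^{1-a}$ for spectrahedra would prove circuit lower bounds, and in \S\ref{sec:examples} we work out examples, including logconcave integrals.

\subsection{Warm-up: samplers as volume certificates}

A random vector $X$ with values in $K$ has differential entropy $h(X)\le\log\vol K$, with equality for the uniform distribution. Hence a sampler of known entropy certifies a lower bound on the volume, even if we never run it.

\paragraph{Controlled Gaussian sums.}
Let $g_1,\dots,g_J$ be independent standard Gaussians in $\R^d$. For a step size $\theta>0$, consider
\begin{equation}\label{eq:control}
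X=x_0+\theta\sum_{j=1}^J(g_j+u_j)\,,\qquad\text{where }u_j\text{ is a function of }g_1,\dots,g_{j-1}\,.
\end{equation}
The entropy of such a sampler has an explicit lower bound:
\begin{equation}\label{eq:entropy}
h(X)\ \ge\ \val:=\frac d2\log(2\pi J\theta^2)-\cost\,,\qquad\cost:=\frac12\sum_{j=1}^J\E|u_j|^2\,.
\end{equation}
Indeed, by the chain rule, the law of $(g_j+u_j)_{j\le J}$ has KL divergence $\cost$ from the standard Gaussian. Thus the law of $X$ has divergence at most $\cost$ from $\mathcal N(x_0,J\theta^2I)$, whose density is at most $(2\pi J\theta^2)^{-d/2}$.

\paragraph{A convex problem.}
Maximizing $\val$ subject to $X\in K$ is a convex problem in the controls $u_j$. It is a discrete form of the variational formulas of \citet{Fol85} and \citet{BD98}; see also \citet{Leh13}. Two things stand between it and an algorithm. The controls range over an infinite-dimensional space, and the constraint $X\in K$ cannot be checked efficiently. We deal with both by adding noise to the optimal sampler.

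\subsection{Results}

\subsubsection{Sums of squares under noise (\S\ref{sec:sos})}

Let $T_\rho$ be the Gaussian noise operator, $T_\rho F(g)=\E_\xi F(\rho g+\sqrt{1-\rho^2}\,\xi)$. Let $\SOS_k$ be the cone of matrix polynomials $\sum_lq_lq_l^\T$, where each $q_l$ is a vector of polynomials of degree at most $k$. Norms $\|\cdot\|_p$ are taken under the Gaussian measure.

\begin{thm}\label{thm:sos}
Let $0<\tau,\delta\le1/2$, and let $F$ be a square-integrable function of a standard Gaussian vector in $\R^M$ whose values are PSD matrices of order $n$. For some $k=O\bigl(\tau^{-2}\log^3\frac{n}{\tau\delta}\bigr)$ that does not depend on $F$ or $M$, there is $\Sigma\in\SOS_k$ with
\[
\|T_{e^{-\tau}}F-\Sigma\|_2\le\delta\,\|F\|_2\,.
\]
\end{thm}

It is immediate that $T_{e^{-\tau}}F$ is close to a low-degree polynomial. The content of the theorem is that the polynomial can be given a certificate of positivity.

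\subsubsection{Deterministic volume approximation (\S\ref{sec:program})}

Our main result is the following.

\begin{thm}\label{thm:main}
Let $0<\eta\le\eps\le1/2$. There is a deterministic algorithm for \eqref{eq:problem} with the following guarantees.
\begin{itemize}
\item (Shadows) It computes $\log\vol K$ within $\eps d$ in time $(N/\eps)^{O(\eps^{-2}\log^3(N/\eps))}\poly(b)$.
\item (Polytopes) It computes $\log\vol K$ within $\eps d+\eta m$ in time $(m/\eta)^{O(\eps^{-2}\log^3(1/\eta))}\poly(b)$.
\end{itemize}
\end{thm}

A bounded polytope has $m>d$. So for fixed $\eps$, the second part gives a factor of $(1+\eps)^m$ in polynomial time for every polytope, and a factor of $(1+\eps)^d$ in polynomial time when $m=O(d)$. The first part gives $(1+\eps)^d$ in quasi-polynomial time for every shadow. When $N=\poly(d)$, it also gives $\exp(d/\log^Cd)$ in quasi-polynomial time for every $C$, and $\exp(d^{1-a})$ in time $\exp(\widetilde O(d^{2a}))$.

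To our knowledge, no deterministic algorithm running in time $2^{o(d)}$ was known to reach $(1+\eps)^d$ for small $\eps$, even for polytopes with $2d$ facets. See Table~\ref{tab}.

\begin{table}[h]
\centering
\begin{tabular}{llll}
\toprule
Input & Factor & Time & Reference\\
\midrule
Membership oracle & $(1+\eps)^d$ & $2^{\Theta(d)}$ & \citet{BF88,DV13}\\
Symmetric polytope & $O(\log(2m/d))^{d/2}$ & polynomial & John ellipsoid; \citet{CP88}\\
Polytope & $C^{m-d}$, $C\approx4.89$ & polynomial & \citet{BR24}\\
\midrule
Polytope & $(1+\eps)^m$ & polynomial & Theorem~\ref{thm:main}\\
Shadow & $(1+\eps)^d$ & quasi-polynomial & Theorem~\ref{thm:main}\\
\bottomrule
\end{tabular}
\caption{\label{tab}Deterministic volume approximation, for a small fixed $\eps$. The oracle upper bound is for symmetric bodies.}
\end{table}

\paragraph{Derivation of the algorithm.}
We restrict the controls in \eqref{eq:control} to polynomials of degree $k$. We replace the constraint $S_i\succeq0$ by the requirement that $S_i$, evaluated at the sampler, be close in $L^2$ to a sum of squares. The result is a semidefinite program, and two facts make it accurate.

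\emph{(1) Its value is not too large.} A feasible sampler may violate some constraints, but the pattern of violations has small entropy. By the Brunn--Minkowski inequality, relaxing the constraints along this pattern adds little volume on average.

\emph{(2) Its value is not too small.} Take an exact uniform sampler and apply $T_{e^{-\eps}}$ to it. The new sampler stays in $K$ by convexity, and its certified entropy drops by only $\eps d$. It is now close to a low-degree polynomial, and its slack matrices are close to sums of squares by Theorem~\ref{thm:sos}. This argument needs no regularity of the exact sampler and no isoperimetric inequality.

\subsubsection{A barrier to higher accuracy (\S\ref{sec:barrier})}

The branching programs below may read each input bit many times. In particular, they include Boolean formulas.

\begin{thm}\label{thm:barrier}
Fix $0<a<1$. Suppose that a deterministic algorithm computes $\log\vol K$ within $d^{1-a}$ for every spectrahedron, in time $t(\ell)\ge\ell$ on inputs of length at most $\ell$. Then the acceptance probability of any branching program of size $s$ can be computed within $1/20$ in deterministic time $O(t(s^{O(1/a)}))$.

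If $t(\ell)=2^{\ell^{o(1)}}$, then $\NEXP$ does not have branching programs of polynomial size. In particular, $\NEXP\not\subset\mathsf{NC}^1$.
\end{thm}

As far as we know, $\NEXP\not\subset\mathsf{NC}^1$ is open. So for spectrahedra of size $\poly(d)$, quasi-polynomial time achieves error $d/\log^Cd$ for every $C$, while error $d^{1-a}$ for any $a>0$ would be a breakthrough in circuit complexity. The same is true of improving the dependence on $\eps$ in Theorem~\ref{thm:main} from $\exp(\poly(1/\eps))$ to $\exp(\eps^{-o(1)})$.

\subsubsection{Examples (\S\ref{sec:examples})}

Theorem~\ref{thm:main} applies to transportation polytopes, linear extensions of posets, convex hulls of points, zonotopes, and truncated PSD cones. It also yields the normalizing constant of a logconcave density whose potential is built from linear, quadratic and norm terms.

\paragraph{Discussion.}
We do not obtain a deterministic $(1+\eps)$-approximation of the volume of a polytope, and that question remains open. Theorem~\ref{thm:barrier} does not bear on it, because the reduction uses matrix inequalities. We also do not know whether a factor of $(1+\eps)^d$ is possible in polynomial time when $m\gg d$. Finally, our running times are impractical; they matter as a contrast with the exponential oracle bound.

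\subsection{Background and related work}

\paragraph{Randomized algorithms.}
Exact volume computation is $\#\mathsf P$-hard for polytopes \citep{DF88}. After the first randomized approximation scheme \citep{DFK91}, the cost of a constant-factor estimate has come down to $\widetilde O(d^3)$ membership queries, by Gaussian cooling \citep{CV18} and faster rounding \citep{LPST26}. For structured bodies, \citet{KV24} combined Gaussian cooling with the Dikin walk. On polytopes, that walk is now known to mix in $\widetilde O(d^2)$ steps from a warm start \citep{CK26,Lu26}, and \citet{GSTY26} sample in $\widetilde O(m)$ iterations.

\paragraph{Deterministic algorithms.}
\citet{DV13} match the oracle lower bound of \citet{BF88}, reaching $(1+\eps)^d$ for symmetric bodies in time $(1/\eps)^{O(d)}$. For general polytopes, the closest earlier result is that of \citet{BR24}, who read off a $C^{m-d}$-approximation from the analytic center. Their bound remains better than ours when $m-d=o(d)$. Sharper estimates are known under further hypotheses, through maximum-entropy approximations for polytopes \citep{BH10} and spectrahedra \citep{DLR22}, and through correlation decay or zero-freeness for special graph polytopes \citep{GS23,BRe24}. The moment hierarchy of \citet{HLS09} converges to the volume in any fixed dimension. Deterministic approximation schemes of a related kind exist for suprema of Gaussian processes \citep{Mek15} and for the free energy of dense Ising models \citep{JKR19}.

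\paragraph{Borrowed ideas.}
Fitting a polynomial map of Gaussian noise to a target distribution is a known method in Bayesian computation \citep{EM12}. Our proof of Lemma~\ref{lem:L4} continues the noise operator to a lens in the complex plane and then applies a conformal map. This technique is due to \citet{EI20}, who used it on the Hamming cube. \citet{LRS15} approximate nonnegative functions by low-degree squares in a weaker sense, against low-degree tests; we have not seen the peeling argument of \S\ref{sec:sos} before. In \S\ref{sec:barrier}, the matrix that records a computation is a variant of Kitaev's clock construction \citep{KSV02}. The step from derandomization to lower bounds follows \citet{IKW02} and \citet{Wil14}.

\subsection{Preliminaries and notation}

\paragraph{Basics.}
We write $|\cdot|$ for the Euclidean norm of a vector and the Frobenius norm of a matrix, and $B(0,r)$ for a Euclidean ball. For a function $f$ of a standard Gaussian vector, $\|f\|_p:=(\E|f|^p)^{1/p}$. Differential entropy is $h$, Shannon entropy is $H$, and logarithms are natural. We may assume that $1/\eps$ and $1/\eta$ are integers.

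\paragraph{Hermite expansions.}
Let $f=\sum_j\Pi_jf$ be the decomposition of $f\in L^2$ by Hermite degree, and let $\Pi_{\le k}:=\sum_{j\le k}\Pi_j$. For complex $|\rho|\le1$, the operator $T_\rho:=\sum_j\rho^j\Pi_j$ is a contraction of $L^2$. For real $\rho$ it agrees with the averaging formula above, so it is a contraction of every $L^p$. Both $T_\rho$ and $\Pi_{\le k}$ fix constants, and hence commute with affine maps of the values. Neither introduces dependence on new variables.

\paragraph{Sums of squares.}
Let $\mathbf h$ list the Hermite polynomials of degree at most $k$, with integer coefficients and squared norms $\alpha!\ge1$. Then $\Sigma\in\SOS_k$ if and only if $\Sigma=(I\otimes\mathbf h)^\T\Gamma(I\otimes\mathbf h)$ for a \emph{Gram matrix} $\Gamma\succeq0$. Averaging Gram matrices shows that $T_\rho$ maps $\SOS_k$ to itself for real $\rho$. If $q$ is a symmetric matrix of polynomials of degree at most $k$, then $q^2\in\SOS_k$.

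\paragraph{Results that we use.}
\begin{itemize}
\item \emph{Interpolation} \citep{Ste56}. Let $U_z$, $0\le\operatorname{Im}z\le2y$, be uniformly bounded operators on $L^2$, weakly continuous in $z$ and weakly analytic inside the strip. Suppose that $U_z$ contracts $L^\infty$ when $\operatorname{Im}z=0$ and contracts $L^2$ when $\operatorname{Im}z=2y$. Then it contracts $L^4$ when $\operatorname{Im}z=y$. The functions may take values in a Hilbert space.
\item \emph{Triangular transport} \citep{Tal96,BKM05}. Let $\gamma$ be the standard Gaussian measure on $\R^M$ and let $\nu\ll\gamma$ be a probability measure. There is a map $\Phi$, whose $i$-th coordinate depends only on the first $i$ variables, such that $\Phi(g)\sim\nu$ and $\frac12\E|\Phi(g)-g|^2\le\KL(\nu\,\|\,\gamma)$ for $g\sim\gamma$.
\item \emph{Moments} \citep{Ber47}. Let $X$ be uniform on a convex body $K\subset\R^d$ with centroid $w$, and let $s$ be affine and nonnegative on $K$. Then $\E s(X)^2\le2s(w)^2$ and $\max_Ks\le(d+1)\,s(w)$.
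\item \emph{Ellipsoid method} \citep[Theorems 3.2.1 and 4.6.1]{GLS88}. Let $C\subset B(0,2^\beta)\subset\R^D$ be a closed convex set that contains a ball of radius $2^{-\beta}$ and has a polynomial-time separation oracle. In deterministic polynomial time in $D$ and $\beta$, one can find a point of $C$, and an ellipsoid inside $C$ whose dilation by $\sqrt D\,(D+1)$ about its center contains $C$.
\end{itemize}

\section{Sums of squares under noise}\label{sec:sos}

The obvious way to prove Theorem~\ref{thm:sos} is to approximate the square root of $T_\rho F$ by a polynomial. This is delicate where $T_\rho F$ is nearly singular. Instead we take the square root first and add noise afterwards. That accounts for only part of the function, but what is left over is again PSD and has at most half the norm, so we can repeat.

\subsection{Polynomial approximation and contraction}

To control the square of an approximation in $L^2$, we need to control the approximation in $L^4$. Truncating the Hermite series does not do this when $\rho$ is close to $1$, but a different summation of the series does. Both lemmas below are proved in \S\ref{pf:sos}.

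\begin{lem}[Approximation in $L^4$]\label{lem:L4}
Let $f\in L^4$ take values in a finite-dimensional Euclidean space, and let $0<t\le1$. For every $k\ge0$, there is a polynomial $q$ of degree at most $k$, with values in the same space, such that
\[
\|T_{e^{-t}}f-q\|_4\le2t^{-2}e^{-kt^2/3}\,\|f\|_4\,.
\]
\end{lem}

The second lemma says that the variance of a nonnegative quantity cannot make up all of its fourth moment.

\begin{lem}[Contraction]\label{lem:contract}
Let $f$ be a random PSD matrix with $\E|f|^4<\infty$. Then $V:=\E f^2-(\E f)^2$ is PSD, and $|V|^2\le\frac14\,\E|f^2|^2$.
\end{lem}

\subsection{Proof of Theorem \ref{thm:sos}}

\begin{proof}
Let $L:=\lceil\log_2(2/\delta)\rceil$, $t:=\tau/L$ and $P:=T_{e^{-t}}$. Starting from $F_0:=F$, define
\[
f_j:=F_j^{1/2}\,,\qquad F_{j+1}:=PF_j-(Pf_j)^2\,.
\]
For each $g$, apply Lemma~\ref{lem:contract} to the random matrix $f_j(e^{-t}g+\sqrt{1-e^{-2t}}\,\xi)$. It shows that $F_{j+1}\succeq0$ and $|F_{j+1}|^2\le\frac14P(|F_j|^2)$ almost everywhere. Thus the recursion is well defined, and $\|F_j\|_2\le2^{-j}\|F\|_2$. Unrolling it gives
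\begin{equation}\label{eq:peel}
T_{e^{-\tau}}F=P^LF=F_L+\sum_{j=0}^{L-1}P^{L-1-j}\bigl[(Pf_j)^2\bigr]\,.
\end{equation}

Set $\zeta:=\delta/(12\sqrt n)$ and $k:=\lceil3t^{-2}\log(2/(\zeta t^2))\rceil=O\bigl(\tau^{-2}\log^3\frac n{\tau\delta}\bigr)$. By Lemma~\ref{lem:L4}, there are symmetric matrix polynomials $q_j$ of degree at most $k$ with $\|Pf_j-q_j\|_4\le\zeta\|f_j\|_4$. Since $|f_j|^2=\tr F_j\le\sqrt n\,|F_j|$, we have $\|f_j\|_4^2\le\sqrt n\,\|F_j\|_2$. By H\"older's inequality,
\[
\|(Pf_j)^2-q_j^2\|_2\le\|Pf_j-q_j\|_4\,\bigl(\|Pf_j\|_4+\|q_j\|_4\bigr)\le3\zeta\sqrt n\,2^{-j}\|F\|_2\,.
\]
The polynomial $\Sigma:=\sum_{j<L}P^{L-1-j}[q_j^2]$ belongs to $\SOS_k$. By \eqref{eq:peel}, its distance from $T_{e^{-\tau}}F$ is at most $(2^{-L}+6\zeta\sqrt n)\,\|F\|_2\le\delta\,\|F\|_2$.
\end{proof}

\section{A semidefinite program for the volume}\label{sec:program}

\subsection{The algorithm}

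We first round the input crudely. See \S\ref{pf:program} for the proof.

\begin{lem}[Normal position]\label{lem:normal}
Let $R:=4(d+d')^2$. After a polynomial-time change of variables, which multiplies $\vol K$ by a known rational number, we may assume that
\[
B(0,1)\subset Q\subset B(0,R)\,,\qquad I\preceq S_i(0)\preceq2I\,,\qquad\|S_i(v)-S_i(v')\|_{\mathrm{op}}\le2\,|v-v'|\,.
\]
\end{lem}

\paragraph{Parameters.}
Let $\kappa:=3$ if $K$ is a polytope, and $\kappa:=8Rn$ otherwise. Set
\[
\delta:=\eps\eta^2\,,\qquad\theta:=\frac{\delta}{32nd^2}\,,\qquad J:=1+\Bigl\lceil\frac{R^2}{\eps\theta^2}\Bigr\rceil\,.
\]
Let $k$ be the larger of $\lceil\eps^{-1}\log(8\kappa/\delta)\rceil$ and the degree that Theorem~\ref{thm:sos} gives for noise $\tau=\eps$ and accuracy $\delta/(8\kappa)$. Thus
\begin{equation}\label{eq:k}
k=O\bigl(\eps^{-2}\log^3(n\kappa/\eta)\bigr)\,.
\end{equation}

\paragraph{The program.}
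The variables are points $x_0\in\R^d$ and $w\in\R^{d+d'}$, numbers $\lambda_1,\dots,\lambda_m$, and the following polynomials in $g_1,\dots,g_J$:
\begin{itemize}
\item controls $u_j$ with values in $\R^d$, of degree at most $k$, where $u_j$ depends only on $g_1,\dots,g_{j-1}$;
\item a lift $Y$ with values in $\R^{d'}$, of degree at most $k$;
\item sums of squares $\Sigma_1,\dots,\Sigma_m\in\SOS_k$, given by their Gram matrices.
\end{itemize}
With $X$ and $\val$ as in \eqref{eq:control} and \eqref{eq:entropy}, we solve
\begin{align}
\max\ \ &\val\tag{$\mathsf{volSDP}$}\label{eq:sdp}\\
\text{s.t.}\ \ &\|S_i(X,Y)-\Sigma_i\|_2\le\delta\lambda_i\,,\qquad S_i(w)\succeq\lambda_iI\,,\qquad\lambda_i\ge\tfrac1{8d}\qquad\forall i\in[m]\,.\nonumber
\end{align}
The algorithm outputs the value it finds. In the Hermite basis, the $L^2$ norm of a polynomial is a weighted Euclidean norm of its coefficients, so this is an explicit convex program with rational constraints.

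The variable $w$ lets the program choose the scale against which each constraint is measured. This freedom is what gives polynomial time for polytopes.

\subsection{Soundness and completeness}

\begin{lem}[Soundness]\label{lem:sound}
Every feasible point of \eqref{eq:sdp} has $\val\le\log\vol K+2\eps d+2\eta m$.
\end{lem}

\begin{proof}
For $\beta\in\R^m_{\ge0}$, define the relaxed body
\[
K(\beta):=\{x:\ \exists y,\ S_i(x,y)+\beta_iS_i(w)\succeq0\ \ \forall i\}\,.
\]
It grows with $\beta$, because $S_i(w)\succ0$. Since $S_i(v)+cS_i(w)=(1+c)\,S_i\bigl(\frac{v+cw}{1+c}\bigr)$, the body $K(c\mathbf 1)$ is a translate of $(1+c)K$. The set $\{(\beta,x):x\in K(\beta)\}$ is convex, so $\log\vol K(\beta)$ is concave in $\beta$ by the Brunn--Minkowski inequality.

Let $E_i:=S_i(X,Y)-\Sigma_i$, and record the violations in the random integers $Z_i:=\lfloor|E_i|/(\eps\lambda_i)\rfloor$. Then $\E Z_i\le\delta/\eps=\eta^2$. Since $\Sigma_i\succeq0$ pointwise,
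\[
S_i(X,Y)\succeq-|E_i|\,I\succeq-\eps(Z_i+1)\,\lambda_iI\succeq-\eps(Z_i+1)\,S_i(w)\,.
\]
Hence $X\in K(\eps(Z+\mathbf 1))$ always. By Jensen's inequality,
\[
h(X\mid Z)\le\E\log\vol K\bigl(\eps(Z+\mathbf 1)\bigr)\le\log\vol K(2\eps\mathbf 1)\le\log\vol K+2\eps d\,.
\]

Among nonnegative integer random variables of a given mean, the geometric one has the largest entropy. Using $\log(1+u)\le\sqrt u$, we get
\[
H(Z_i)\le\log(1+\eta^2)+\eta^2\log(1+\eta^{-2})\le2\eta\,.
\]
The claim now follows from $\val\le h(X)\le h(X\mid Z)+\sum_iH(Z_i)$.
\end{proof}

\begin{lem}[Completeness]\label{lem:complete}
The program \eqref{eq:sdp} has a point with $\val\ge\log\vol K-2\eps d$ that satisfies the stronger constraints
\[
\|S_i(X,Y)-\Sigma_i\|_2\le\tfrac12\delta\lambda_i\,,\qquad S_i(w)\succeq2\lambda_iI\,,\qquad\lambda_i\ge\tfrac1{4d}\,.
\]
At this point, $\cost$ and the norms of all variables are at most $\poly(N/\eta)$.
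\end{lem}

\begin{proof}
Let $\rho:=e^{-\eps}$, $\theta_0:=\theta/\rho$ and $\sigma^2:=(J-1)\,\theta_0^2\ge R^2/\eps$.

\emph{An exact sampler.} Let $\mu$ be uniform on $K$. Since $K\subset B(0,R)$,
\begin{equation}\label{eq:kl}
\mathcal D:=\KL\bigl(\mu\,\|\,\mathcal N(0,\sigma^2I)\bigr)\le\frac d2\log(2\pi\sigma^2)-\log\vol K+\eps\,.
\end{equation}
Let $\nu$ be the measure on sequences $(z_1,\dots,z_{J-1})$ whose density with respect to the standard Gaussian is $\frac{\mathrm d\mu}{\mathrm d\mathcal N(0,\sigma^2I)}$ evaluated at $\theta_0\sum_jz_j$. Under $\nu$ the sum $\theta_0\sum_jz_j$ has law $\mu$, and the divergence of $\nu$ from the Gaussian is $\mathcal D$. Triangular transport gives functions $a_j=a_j(g_1,\dots,g_j)$ such that
\[
X^\circ:=\theta_0\sum_{j<J}(g_j+a_j)\sim\mu\,,\qquad\frac12\sum_{j<J}\|a_j\|_2^2\le\mathcal D\,.
\]
Let $Y^\circ$ be the point of least norm with $(X^\circ,Y^\circ)\in Q$, and put $F_i:=S_i(X^\circ,Y^\circ)\succeq0$.

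\emph{Noise, truncation and delay.} The function $a_j$ depends on $g_j$, so it is not an admissible control at step $j$. We apply it one step later. Set $u_1:=0$ and
\[
x_0:=\E X^\circ\,,\qquad u_{j+1}:=\rho^{-1}\,\Pi_{\le k}T_\rho(a_j-\E a_j)\,,\qquad Y:=\Pi_{\le k}T_\rho Y^\circ\,.
\]
Since $T_\rho g_j=\rho g_j$ and $\rho\theta_0=\theta$, the sampler \eqref{eq:control} equals
\begin{equation}\label{eq:X}
X=\Pi_{\le k}T_\rho X^\circ+\theta g_J\,.
\end{equation}
On functions of mean zero, $T_\rho$ has $L^2$ norm at most $\rho$. Hence $\|u_{j+1}\|_2\le\|a_j\|_2$ and $\cost\le\mathcal D$. By \eqref{eq:kl},
\[
\val\ge\log\vol K+\frac d2\log\frac{J\theta^2}{\sigma^2}-\eps\ge\log\vol K-\eps d-\eps\,.
\]

\emph{The scales.} We choose $w$ and $\lambda_i$ so that
\[
S_i(w)\succeq2\lambda_iI\,,\qquad\lambda_i\ge\tfrac1{4d}\,,\qquad\|F_i\|_2\le\kappa\lambda_i\,.
\]
For a polytope, let $w$ be the centroid and $\lambda_i:=S_i(w)/2$. The moment inequalities give $\lambda_i\ge S_i(0)/(2d+2)\ge1/(4d)$ and $\|F_i\|_2\le2\sqrt2\,\lambda_i$. Otherwise let $w:=0$ and $\lambda_i:=1/2$. Then $|F_i|\le2(1+R)\sqrt n\le\kappa\lambda_i$ by Lemma~\ref{lem:normal}.

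\emph{The sums of squares.} Theorem~\ref{thm:sos} gives $\Sigma_i\in\SOS_k$ with $\|T_\rho F_i-\Sigma_i\|_2\le\delta\lambda_i/8$. The truncation error is
\[
\|T_\rho F_i-\Pi_{\le k}T_\rho F_i\|_2\le\rho^k\|F_i\|_2\le\delta\lambda_i/8\,.
\]
Since $S_i$ is affine, \eqref{eq:X} and Lemma~\ref{lem:normal} give
\[
\|S_i(X,Y)-\Pi_{\le k}T_\rho F_i\|_2\le2\theta\sqrt{nd}\le\frac{\delta}{16d}\le\delta\lambda_i/4\,.
\]
These three errors add up to $\delta\lambda_i/2$.

\emph{The size of the point.} The vectors $x_0$ and $w$ and the polynomial $Y$ have norm at most $R$, and $\lambda_i\le1+R$. As $K\supset B(0,1)$, \eqref{eq:kl} gives $\cost\le\poly(N/\eta)$. The Gram matrix of $\Sigma_i$ has trace at most $\E\tr\Sigma_i\le\sqrt n\,(\kappa+1)\lambda_i$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

The slack in Lemma~\ref{lem:complete} allows the ellipsoid method to find a point that is almost as good. We give the details in \S\ref{pf:program}.

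\begin{lem}\label{lem:solve}
A feasible point of \eqref{eq:sdp} with $\val\ge\log\vol K-4\eps d$ can be found in deterministic time $(N/\eta)^{O(k)}\poly(b)$.
\end{lem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We evaluate $\val$ at the point of Lemma~\ref{lem:solve}, and undo the change of variables in Lemma~\ref{lem:normal}, both to a total precision of $\eps$. By Lemma~\ref{lem:sound}, the result is within $5\eps d+2\eta m$ of $\log\vol K$. Dividing $\eps$ and $\eta$ by $5$ makes the error at most $\eps d+\eta m$.

For a polytope we have $n=1$, $\kappa=3$ and $N\le2m$, so \eqref{eq:k} gives $k=O(\eps^{-2}\log^3(1/\eta))$. For a shadow we take $\eta=\eps/m$ and halve $\eps$. Then \eqref{eq:k} gives $k=O(\eps^{-2}\log^3(N/\eps))$.
\end{proof}

\section{A barrier to higher accuracy}\label{sec:barrier}

A branching program is a directed acyclic graph in which each inner node reads one input bit and follows one of two edges, until it reaches an accepting or a rejecting sink. Its size is its number of nodes. Every $\mathsf{NC}^1$ function has branching programs of polynomial size.

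\subsection{From branching programs to spectrahedra}

We first encode the output of a program in the least singular value of an affine matrix function. Both lemmas below are proved in \S\ref{pf:barrier}.

\begin{lem}\label{lem:matrix}
Consider a branching program of size $s$, with $r\le s$ inputs and acceptance probability $p$. In time $\poly(s)$, one can construct integer square matrices $A_0,\dots,A_r$ and a rational number $1/\poly(s)\le\omega\le1$ with the following property. If $A(y):=A_0+\sum_iy_iA_i$ and
\[
\varphi(y):=\min\{\omega,\ \sigma_{\min}(A(y))^2\}\,,
\]
then $|\omega^{-1}\,\E\varphi(y)-p|\le0.03$ for $y$ uniform on $[0,1]^r$.
\end{lem}

The function $\varphi$ is not concave. It becomes concave after we subtract a quadratic, and the integral of the quadratic is known.

\begin{lem}\label{lem:lmi}
Let $\Lambda:=1+\sum_{i\ge1}|A_i|^2$. The set
\[
K_0:=\{(y,t):\ y\in[0,1]^r,\ \Lambda|y|^2-\varphi(y)\le t\le\Lambda(r+1)\}
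\]
is a spectrahedron that satisfies the assumptions of \eqref{eq:problem}, and its description can be written in time $\poly(s)$. Its volume is $\Lambda(1+2r/3)+\E\varphi(y)$.
\end{lem}

\subsection{Proof of Theorem \ref{thm:barrier}}

\begin{proof}
Let $U:=\Lambda(r+2)\ge\vol K_0$. The Cartesian power $K_0^q$ is a spectrahedron of dimension $d=q(r+1)$, and $\log\vol K_0^q=q\log\vol K_0$. So one call to the algorithm gives $\log\vol K_0$ within
\[
d^{1-a}/q\le(r+1)\,q^{-a}\,.
\]
For a suitable $q=s^{O(1/a)}$, this is at most $\omega/(200U)$. We then know $\vol K_0$ within $\omega/100$. By Lemmas~\ref{lem:matrix} and~\ref{lem:lmi}, we know $p$ within $0.04$, which proves the first claim.

Now let $t(\ell)=2^{\ell^{o(1)}}$, and suppose that $\NEXP$ has branching programs of polynomial size. Then $\NEXP\subset\mathsf P/\mathrm{poly}$, which implies $\NEXP=\mathsf{MA}$ \citep{IKW02}. Moreover, circuit evaluation is in $\NEXP$, so each gate of any circuit is computed by a branching program of size polynomial in that of the circuit.

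Take a language in $\mathsf{MA}$ and an input of length $\ell$. Nondeterministically guess Merlin's message. Arthur's test is then a circuit in his random bits, and we guess a branching program of polynomial size for each of its gates. From these we build one branching program that checks two things on the given random bits:
\begin{itemize}
\item each guessed program agrees with its gate's operation applied to the programs of that gate's inputs, or with the corresponding random bit;
\item the program of the output gate accepts.
\end{itemize}
For any guess, this program accepts only random strings that Arthur accepts. For the right guess it accepts all of them. We estimate its acceptance probability within $1/20$, and accept if the estimate exceeds $1/2$.

This decides the language in nondeterministic time $2^{\ell^{o(1)}}$. Hence $\NEXP\subset\mathsf{NTIME}(2^\ell)$, contradicting the nondeterministic time hierarchy theorem.
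\end{proof}

\section{Examples}\label{sec:examples}

Throughout this section, $\eps>0$ is fixed and all algorithms are deterministic.

\subsection{Polytopes}

\paragraph{Transportation polytopes.}
The nonnegative $p\times q$ matrices with given positive row and column sums form a polytope with $d=(p-1)(q-1)$ and $m=pq\le4d$. We approximate its volume within $(1+\eps)^d$ in polynomial time, for arbitrary margins.

\paragraph{Linear extensions.}
The number of linear extensions of a poset on $d$ elements is $d!$ times the volume of its order polytope \citep{Sta86}. Graph entropy determines this number within a factor of $e^d$ \citep{KK95}. We obtain $(1+\eps)^d$ in quasi-polynomial time, and in polynomial time if there are $O(d)$ cover relations.

\paragraph{Convex hulls and zonotopes.}
The convex hull of a list of points is a projection of a simplex, and a zonotope is a projection of a cube. Both may have exponentially many facets. The first part of Theorem~\ref{thm:main} still gives $(1+\eps)^d$, in time quasi-polynomial in the number of points or generators.

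\subsection{PSD cones and logconcave integrals}

The truncated PSD cone from the introduction is a spectrahedron, so Theorem~\ref{thm:main} applies whenever it is strictly feasible. We can also integrate over it. See \S\ref{pf:examples} for the proof.

\begin{cor}\label{cor:integral}
In the setting of \eqref{eq:problem}, let $c$ be a rational vector with entries of bit length at most $b$, and let $f(x):=\min\{c^\T(x,y):(x,y)\in Q\}$. Then $\log\int_Ke^{-f}$ can be computed within $\eps d$ in the time bound that Theorem~\ref{thm:main} gives for shadows.
\end{cor}

Linear functions, convex quadratics and Euclidean norms have semidefinite epigraphs. Adding one variable for each term, as \citet{KV24} do, puts any sum of them on a bounded domain in this form.

\section{Proofs}

\subsection{Sums of squares under noise (\S\ref{sec:sos})}\label{pf:sos}

\begin{proof}[Proof of Lemma~\ref{lem:L4}]
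For real $z$, the operator $T_{\tanh z}$ contracts $L^\infty$. For $|\operatorname{Im}z|\le\pi/4$ we have $|\tanh z|\le1$, so it contracts $L^2$. By interpolation and conjugation, it contracts $L^4$ whenever $|\operatorname{Im}z|\le\pi/8$.

The function $\operatorname{artanh}$ maps the open unit disc onto the strip $|\operatorname{Im}z|<\pi/4$. Let
\[
\phi(\zeta):=\tanh\bigl(\tfrac12\operatorname{artanh}\zeta\bigr)=\frac{\zeta}{1+\sqrt{1-\zeta^2}}\,.
\]
Then $\zeta\mapsto T_{\phi(\zeta)}f$ is a holomorphic map from the disc to $L^2$, and all of its values have $L^4$ norm at most $\|f\|_4$. Write its Taylor series as $\sum_j\zeta^jf_j$. Cauchy's integral formula, on circles of radius tending to $1$, gives $\|f_j\|_4\le\|f\|_4$.

We have $T_{\phi(\zeta)}f=\sum_i\phi(\zeta)^i\,\Pi_if$, where $\phi(0)=0$ and $\phi$ has real Taylor coefficients. Hence $f_j$ is a real linear combination of $\Pi_0f,\dots,\Pi_jf$, and so is a polynomial of degree at most $j$.

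Finally, $\phi(1/\cosh t)=e^{-t}$. The polynomial $q:=\sum_{j\le k}(\cosh t)^{-j}f_j$ therefore satisfies
\[
\|T_{e^{-t}}f-q\|_4\le\frac{(\cosh t)^{-k}}{\cosh t-1}\,\|f\|_4\,.
\]
It remains to use $\cosh t-1\ge t^2/2$ and $\log\cosh t\ge t^2/3$, which hold on $[0,1]$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:contract}]
Let $\bar f:=\E f$. Then $V=\E(f-\bar f)^2\succeq0$. For numbers $v,s\ge0$, the AM--GM inequality gives
\[
\tfrac18s^4+\sqrt2\,v^{3/2}s\ge3\bigl(\tfrac18\cdot\tfrac12\bigr)^{1/3}vs^2\ge vs^2\,.
\]
Apply this to each eigenvalue $v_i$ of $V$ and each eigenvalue $s_j$ of $f$. Multiply by the squared inner product of the two unit eigenvectors, and sum over $i$ and $j$. The result is
\[
\tr(Vf^2)\le\tfrac18\tr f^4+\sqrt2\,\tr(V^{3/2}f)\,.
\]
Taking expectations,
\[
\tr V^2=\E\tr(Vf^2)-\tr(V\bar f^2)\le\tfrac18\,\E\tr f^4+\sqrt2\,\tr(V^{3/2}\bar f)-\tr(V\bar f^2)\,.
\]
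The last two terms sum to $\frac12\tr V^2-|V^{1/2}\bar f-V/\sqrt2|^2\le\frac12\tr V^2$. Rearranging gives $\tr V^2\le\frac14\E\tr f^4$, which is the claim.
\end{proof}

\subsection{The semidefinite program (\S\ref{sec:program})}\label{pf:program}

\begin{proof}[Proof of Lemma~\ref{lem:normal}]
Let $D:=d+d'$. Gaussian elimination gives a separation oracle for $Q$. The ellipsoid method then returns rational $v_0$ and $G\succ0$ with
\[
v_0+G^{1/2}B(0,1)\subset Q\subset v_0+\sqrt D\,(D+1)\,G^{1/2}B(0,1)\,.
\]
An approximate Cholesky factorization gives a rational lower-triangular $W$ with $G/4\preceq WW^\T\preceq G$. The substitution $v=v_0+Wv'$ puts $Q$ between $B(0,1)$ and $B(0,R)$. Since $W$ is lower triangular, the substitution acts on $K$ through the leading $d\times d$ block of $W$, whose determinant we know.

The origin is now interior to $Q$, so it is a convex combination of points of $Q$ that gives positive weight to a strictly feasible one. Hence $S_i(0)\succ0$, and a rational congruence achieves $I\preceq S_i(0)\preceq2I$. For a unit vector $v$ we have $S_i(\pm v)\succeq0$, that is, $-S_i(0)\preceq S_i(v)-S_i(0)\preceq S_i(0)$. This gives the Lipschitz bound.
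\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:solve}]
There are $dJ=\poly(N/\eta)$ scalar Gaussian variables, so the program has $(N/\eta)^{O(k)}$ real variables in the Hermite basis. Its data are rational and computable in time $(N/\eta)^{O(k)}\poly(b)$. The semidefinite constraints can be separated by Gaussian elimination. The constraints $\|S_i(X,Y)-\Sigma_i\|_2^2/\lambda_i\le\delta^2\lambda_i$, and upper bounds on $\cost$, can be separated by their gradients.

Let $c^*$ be the cost of the point in Lemma~\ref{lem:complete}. We restrict the program to a ball of radius $\poly(N/\eta)$ that contains this point with room to spare. On that ball, the cost and the expressions in \eqref{eq:sdp} are $2^\beta$-Lipschitz for some $\beta=(N/\eta)^{O(k)}\poly(b)$.

Add $2^{-C\beta}I$ to each Gram matrix of the point, for a large constant $C$. By the slack in Lemma~\ref{lem:complete}, the ball of radius $2^{-2C\beta}$ around the new point is feasible, and $\cost\le c^*+\eps$ on it.

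For each multiple $c$ of $\eps$ up to $\poly(N/\eta)$, we run the ellipsoid method with the extra constraint $\cost\le c$, and keep the best feasible point found. The run with $c\in[c^*+\eps,c^*+2\eps]$ succeeds. Hence $\val\ge\log\vol K-2\eps d-2\eps$.
\end{proof}

\subsection{The barrier (\S\ref{sec:barrier})}\label{pf:barrier}

\begin{proof}[Proof of Lemma~\ref{lem:matrix}]
By padding, we may assume that $s$ is larger than a suitable constant. Order the nodes topologically and run the program in $s$ rounds. Round $j$ reads the variable of node $j$, and moves only if the current node is $j$.

\emph{A Markov chain.} Given $y\in[0,1]^r$, replace each reading of the $i$-th bit by the majority of $10^4s^3+1$ fresh coins of bias $y_i$. Keeping the count of heads in the state gives a Markov chain with $L=\poly(s)$ steps on $\poly(s)$ states. Its column-stochastic transition matrices $P_1(y),\dots,P_L(y)$ are affine in $y$ with integer coefficients. Let $\pi_0$ be the point mass at the start, $\pi_j:=P_j\cdots P_1\pi_0$, and $\chi$ the indicator vector of the accepting states. The chain accepts with probability $\alpha(y):=\chi^\T\pi_L$.

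Call $y$ \emph{good} if $|y_i-\frac12|\ge1/(100s)$ for all $i$. A uniform $y$ is good with probability at least $0.98$. Rounding $y$ gives a uniform input $x\in\{0,1\}^r$. For good $y$, Hoeffding's inequality shows that $\alpha(y)$ is within $se^{-2s}$ of the output of the program on $x$.

\emph{The matrix.} For a scalar $v_0$ and vectors $v_1,\dots,v_L$ indexed by the states, let
\[
A(y)\,v:=\bigl(v_1-v_0P_1\pi_0,\ \ v_2-P_2v_1,\ \dots,\ v_L-P_Lv_{L-1},\ \ \chi^\T v_L\bigr)\,.
\]
This is a square matrix, of some order $\ell=\poly(s)$. Set $\omega:=1/(9\ell^3)$.

The vector $v=(1,\pi_1,\dots,\pi_L)$ has $|v|\ge1$ and $|A(y)v|=\alpha(y)$. Hence $\sigma_{\min}(A(y))\le\alpha(y)$.

Conversely, suppose that $\alpha(y)\ge1/2$. Take any $v$, and let $\beta$ be the $\ell_1$ norm of $A(y)v$. Stochastic matrices contract the $\ell_1$ norm, so $\|v_j-v_0\pi_j\|_{\ell_1}\le\beta$ for all $j$, and
\[
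|v_0|\,\alpha(y)\le|\chi^\T v_L|+\|v_L-v_0\pi_L\|_{\ell_1}\le\beta\,.
\]
Thus $|v_0|\le2\beta$ and $\|v_j\|_{\ell_1}\le3\beta$. It follows that $|v|\le3\ell\beta\le3\ell^{3/2}\,|A(y)v|$, which means $\sigma_{\min}(A(y))^2\ge\omega$.

Therefore, for good $y$, we have $\varphi(y)=\omega$ if the program accepts $x$, and $\varphi(y)\le s^2e^{-4s}\le\omega/100$ if it rejects. Since $0\le\varphi\le\omega$ everywhere, the claim follows.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:lmi}]
Let $\mathcal A:=[A_1\ \cdots\ A_r]$ and $\hat y:=y\otimes I$, so that $A(y)=A_0+\mathcal A\hat y$. The matrix $G:=\Lambda I-\mathcal A^\T\mathcal A$ satisfies $G\succeq I$. Consider the constraints $0\le y_i\le1$, $t\le\Lambda(r+1)$, and
\[
\begin{pmatrix}tI+A_0^\T A_0+A_0^\T\mathcal A\hat y+\hat y^\T\mathcal A^\T A_0&\hat y^\T G\\ G\hat y&G\end{pmatrix}\succeq0\,,\qquad
\begin{pmatrix}t+\omega&\Lambda y^\T\\ \Lambda y&\Lambda I\end{pmatrix}\succeq0\,.
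\]
Both matrices are affine in $(y,t)$. Since $\hat y^\T\hat y=|y|^2I$, their Schur complements are
\[
(t-\Lambda|y|^2)\,I+A(y)^\T A(y)\qquad\text{and}\qquad t+\omega-\Lambda|y|^2\,.
\]
Together they say that $t\ge\Lambda|y|^2-\varphi(y)$, so the constraints describe $K_0$.

The set $K_0$ lies in $[0,1]^r\times[-1,\Lambda(r+1)]$, and all constraints hold strictly on $(0,1)^r\times(\Lambda r,\Lambda(r+1))$. This verifies the assumptions of \eqref{eq:problem}. Integrating over $t$ and using $\E|y|^2=r/3$ gives the volume.
\end{proof}

\subsection{Examples (\S\ref{sec:examples})}\label{pf:examples}

\begin{proof}[Proof of Corollary~\ref{cor:integral}]
Let $f_*:=\min f$ and $\mathcal V(t):=\vol\{f\le f_*+t\}$, so that
\[
\int_Ke^{-f}=e^{-f_*}\int_0^\infty e^{-t}\,\mathcal V(t)\,\mathrm dt\,.
\]
The function $\mathcal V$ is nondecreasing, and $\mathcal V(t)/t^d$ is nonincreasing by convexity. So the integral over $t$ is at least $\mathcal V(1)/e$, and its tail beyond $t_1\ge1$ is at most $\mathcal V(1)\int_{t_1}^\infty t^de^{-t}\,\mathrm dt$. For some $t_1=O(d\log(2d/\eps))$, this tail is at most an $\eps$ fraction of the integral.

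With the ellipsoid method, compute a rational $\hat f\in[f_*+\eps,f_*+2\eps]$. By monotonicity of $\mathcal V$, the sum
\[
\sum_{0\le j\le t_1/\eps}\eps\,e^{-\hat f-j\eps}\,\vol\{f\le\hat f+j\eps\}
\]
is within a factor of $e^{O(\eps)}$ of $\int_Ke^{-f}$.

Each level set in the sum is the shadow of $Q\cap\{c^\T v\le\hat f+j\eps\}$. Shrinking $Q$ toward a minimizer of $c^\T v$ shows that this set is strictly feasible and contains a ball of radius $\eps\,2^{-\poly(b,N)}$. We apply Theorem~\ref{thm:main} to each term, and divide $\eps$ by a constant.
\end{proof}

\end{document}
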